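# Base change for every reductive group along Galois extensions of degree prime to 30

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a number field $F$, and let $E/F$ be a Galois extension of degree prime to $30$. We prove that every automorphic representation of $G(\mathbb A_F)$ has a weak base change to $G(\mathbb A_E)$. No local hypothesis is imposed. For groups of classical type it suffices that the degree be odd. For a class of groups containing $\mathrm{GSp}_{2n}$ and all forms of $G_2$, $F_4$ and $E_8$, we also prove compatibility at all split and all unramified places, an exact identity between multiplicities, and a descent theorem.

## 1. Introduction

Chan [Ch] proves a case of Langlands functoriality for $\mathrm{GSp}_4$ by comparing a twisted trace formula with the trace formulas of its endoscopic groups. He treats one group, and assumes two elliptic local components. The ultimate aim of this method is functoriality for arbitrary groups with no local conditions. We achieve this for base change, in all degrees that avoid a few small primes.

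Let $\pi$ and $\Pi$ be automorphic representations of $G(\mathbb A_F)$ and $G(\mathbb A_E)$. Then $\Pi$ is a *weak base change* of $\pi$ if, for almost all $v$ and all $w\mid v$, the unramified parameter of $\Pi_w$ is the restriction of that of $\pi_v$.

### 1.1. Previous results

- Solvable base change is known for $\mathrm{GL}_2$ (Saito, Shintani, Langlands [L1]) and for $\mathrm{GL}_n$ (Arthur–Clozel [AC]).
- Chan and Flicker [CF] studied cyclic base change of odd degree for $U(3)$.
- For quasi-split classical groups and $\mathrm{GSp}_4$ one can pass through $\mathrm{GL}_N$, using the endoscopic classification [Ar2, Mo, GT], completed by [AGIKMS, HD]. Xu [Xu] has a partial classification for similitude groups.
- For general groups, the best result I know is that of Labesse [Lab]. It gives cyclic base change for cuspidal representations that are Steinberg at two or more places.

To my knowledge, for an exceptional group no nontrivial extension was known along which every automorphic representation has a base change.

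### 1.2. New results

Write $G_{\rm ad}=\prod_i\mathrm{Res}_{F_i/F}G_i$ with $G_i$ absolutely simple. Define:

- $n(G)=30$ if some $G_i$ has type $E_8$;
- otherwise, $n(G)=6$ if some $G_i$ has type $G_2,F_4,E_6,E_7$ or trialitarian $D_4$;
- otherwise, $n(G)=2$.

**Theorem A.** *Let $G$ be any connected reductive group over a number field $F$. Let $E/F$ be a Galois extension of degree prime to $n(G)$. Then every automorphic representation of $G(\mathbb A_F)$ has a weak base change to $G(\mathbb A_E)$.*

We deduce this from sharper results for a class of groups that includes a central extension of every absolutely simple adjoint group. Let $\Gamma_0$ be the image of $\Gamma=\mathrm{Gal}(\bar F/F)$ in the automorphism group of the based root datum of $G$. Call $G$ **standard** if:

- $G_{\rm der}$ is simply connected and $Z(G)$ is an induced torus;
- $\Gamma_0$ is isomorphic to a subgroup of $S_3$, and if it is all of $S_3$, its orbits on the simple roots have size $1$ or $3$.

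Call a prime $\ell$ **admissible** if it is odd, prime to $|\Gamma_0|$, and good for the root system. For odd $\ell$, good means $\ell\ne3$ if there is an exceptional factor, and $\ell\ne5$ if there is a factor $E_8$.

Until §7, $G$ is standard and $E/F$ is cyclic of admissible prime degree $\ell$, with generator $\theta$. All archimedean places split in $E$. Fix a finite set $S$ of places containing the archimedean places and those ramified in $E$, and a reductive model of $G$ outside $S$. Let $S_0\subset S$ be the set of places of $S$ that do not split in $E$.

We say that $\Pi$ **lifts** $\pi$ if:

- at every $v\notin S$, both are spherical and the parameters of $\Pi$ above $v$ are the restrictions of that of $\pi_v$;
- at every $v$ that splits in $E$, we have $\Pi_w\cong\pi_v$ for all $w\mid v$.

Let $\mathcal A(G)$ be the set of irreducible constituents of the representations $\mathrm{Ind}_P^G\tau$. Here $P$ is a parabolic $F$-subgroup, possibly $G$, and $\tau$ is a unitary discrete automorphic representation of its Levi quotient. A member of $\mathcal A(G)$ is **Eisenstein** if it arises from some $P\ne G$. Write $m(\pi)$ for the multiplicity of $\pi$ in the discrete spectrum.

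**Theorem B.** *Every automorphic representation $\pi$ of $G(\mathbb A_F)$ that is spherical outside $S$ has an automorphic lift. If $\pi\in\mathcal A(G)$, the lift can be chosen in $\mathcal A(G_E)$.*

For example, let $F$ be totally real and let $\pi$ be a cuspidal representation of $\mathrm{GSp}_{2n}$, of any level, that is discrete series at infinity. Iterating Theorem B gives a base change with the same archimedean components along any Galois extension of odd degree. This base change is discrete, since a representation unitarily induced from a proper parabolic subgroup has no discrete series constituent. It is then cuspidal by [Wa].

For $\theta$-invariant $\Pi$, fix a factorizable intertwining operator whose $\ell$-th power is $1$. We take it to be the cyclic shift at split places and to fix the spherical vectors outside $S$. This defines the twisted character of $\Pi$, and an action of $\theta$ on the multiplicity space of $\Pi$ in the discrete spectrum. Let $m_\theta(\Pi)$ be the trace of that action, and put $m_\theta(\Pi)=0$ for non-invariant $\Pi$. If $\Pi$ is invariant and $\ell\nmid m(\Pi)$, then $m_\theta(\Pi)\neq0$. Let $r$ be the $F$-rank of $Z(G)$.

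**Theorem C.** *Let $\Pi_0\in\mathcal A(G_E)$ be discrete, $\theta$-invariant and spherical outside $S$. Let $\mathcal X$ be the set of $\Pi\in\mathcal A(G_E)$ that agree with $\Pi_0$ outside $S_0$. Let $\mathcal Y$ be the set of $\pi\in\mathcal A(G)$ that $\Pi_0$ lifts.*

1. *Suppose that no member of $\mathcal X$ is Eisenstein. Then for functions $\phi,f$ at $S_0$ that match in the sense of §4,*
$$\sum_{\Pi\in\mathcal X}m_\theta(\Pi)\,\mathrm{tr}\,\Pi_{S_0}(\phi)=\ell^{-r}\sum_{\pi\in\mathcal Y}m(\pi)\,\mathrm{tr}\,\pi_{S_0}(f).$$
*If moreover $\mathcal Y\neq\emptyset$, then $m_\theta(\Pi)\ne0$ for some $\Pi\in\mathcal X$.*
2. *(Descent.) Suppose that $G$ is quasi-split at the places of $S_0$. If $\Pi_0$ is not Eisenstein and $m_\theta(\Pi_0)\ne0$, then $\Pi_0$ lifts some $\pi\in\mathcal A(G)$.*

### 1.3. Method and scope

The stabilized twisted trace formula expresses the twisted spectrum of $G_E$ through stable distributions. For general groups these are not known to be positive, so the contribution of a given $\pi$ might cancel. Local hypotheses are the traditional way to prevent this.

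We show that in admissible degree the twisted and ordinary stabilizations agree *term by term*. The twisted trace formula therefore equals a multiple of the ordinary trace formula of $G$, where multiplicities are nonnegative. We never need to understand an individual stable distribution.

We use the stabilization of Mœglin and Waldspurger [MW]. Its last input, the twisted weighted fundamental lemma, is supplied by Halleck-Dubé's preprint [HD], following Chaudouard–Laumon and Waldspurger. We do not treat degrees that share a factor with $n(G)$. Theorem C(2) is in fact false for $\mathrm{GSp}_4$ and $\ell=2$; see the end of §6.

## 2. Notation and quoted results

Put $R=\mathrm{Res}_{E/F}G_E$ and $\tilde R=R\theta$. Over $\bar F$ we have $R=G^\ell$, the automorphism $\theta$ is a cyclic shift, and $G=R^\theta$ is the diagonal.

Dually, $\hat R=\hat G^\ell$ and $\hat\theta$ is a cyclic shift. The group $\Gamma$ acts on $\hat R$ through $\Gamma_0\times\mathrm{Gal}(E/F)$, factorwise and by shifts. It maps onto this product, since the two orders are coprime. Base change corresponds to the diagonal map $\mathrm{diag}:{}^LG\to{}^LR$.

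Put $Z=Z(\hat G)$. This is a torus, because $G_{\rm der}$ is simply connected. Because $Z(G)$ is connected, $\hat G_{\rm der}$ is simply connected. By Steinberg's theorem, centralizers of semisimple elements of $\hat G$ are therefore connected.

We use the conventions of [MW] for both $G$ and $\tilde R$. We write an endoscopic datum as $e=(H,\xi,s)$, where $\xi$ is an $L$-embedding of ${}^LH$ whose image centralizes $s$. We will see in §3 that all the data we need have this form. Test functions are smooth, compactly supported, and $K$-finite at infinity.

Over a local field $k$, a transfer $f^e$ of $f$ is characterized by
$$SO_y(f^e)=\sum_\gamma\Delta(y,\gamma)\,O_\gamma(f),\tag{2.1}$$
and likewise for $\tilde R$, with a factor $\tilde\Delta$. Here $y\in H(k)$ is strongly $G$-regular. Both factors include the term $|D^G(y)/D^H(y)|^{1/2}$. All the centralizers involved are isomorphic to one torus, and we give them the same Haar measure. (The additional powers of $|\ell|_k$ in [MW, I.2.4] cancel against the measure convention used there.)

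We quote four results.

**(Q1) Transfer and the fundamental lemma** [N, W, LMW, LW]. Transfers exist, in ordinary and in twisted endoscopy. For unramified data and normalized transfer factors, the homomorphism of spherical Hecke algebras dual to $\xi$ is a transfer. This holds in every residue characteristic.

**(Q2) The image of transfer** ([Ar1, Theorem 6.2], [MW, I.4.11]). Let $G$ be quasi-split over a $p$-adic field. Let $\Phi$ be a conjugation-invariant function on the strongly regular set, and put $\Phi^e(y)=\sum_\gamma\Delta(y,\gamma)\Phi(\gamma)$. By Fourier inversion, $\Phi$ is determined by the $\Phi^e$ with $e$ elliptic. If each such $\Phi^e$ is the stable orbital integral of a test function, then $\Phi$ is the orbital integral of a test function.

In the references, the image of transfer is cut out by invariance under automorphisms of the data and by agreement of constant terms. These conditions follow from pointwise identities between transfer factors, so they hold for every family of the form $(\Phi^e)$.

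**(Q3) Global normalization** ([KS, §7.3], [MW, VI.3.6]). Suppose a global datum has a pair of corresponding $F$-rational strongly regular elements. Then its canonical adelic transfer factor is the product of the local factors that equal $1$ on this pair.

**(Q4) Stabilization** ([MW, VI.5.1, X.8.1], [HD]). Let $\tilde X$ be $G$ or $\tilde R$, with underlying group $X$. Let $I^{\tilde X}_\nu$ be the discrete part of the trace formula with infinitesimal character $\nu$. It is formed from representations trivial on $A_\infty$, the connected real points of the maximal split central torus of $\mathrm{Res}_{F/\mathbb Q}X$. Then
$$I^{\tilde X}_\nu(\phi)=\sum_{e\text{ elliptic}}\iota(e)\sum_{\nu'\mapsto\nu}\mathcal S^H_{\nu'}(\phi^e).\tag{2.2}$$
The stable distribution $\mathcal S^H_{\nu'}$ depends only on $H$ and $\nu'$. With $\tau$ denoting the Tamagawa number,
$$\iota(e)=\frac{\tau(X)}{\tau(H)}\cdot\frac{|\pi_0(Z(\hat X)^{\Gamma,0}\cap\hat H)|}{|\mathrm{Aut}(e)/\hat H|\;\,|\det(1-\theta\mid\mathfrak a_X/\mathfrak a_X^\theta)|}.\tag{2.3}$$
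Here $\theta=1$ if $\tilde X=G$.

By the definition of the discrete part,
$$I^G_\nu(f)=\sum_{\pi\in\mathcal A(G)}a(\pi)\,\mathrm{tr}\,\pi(f),\qquad I^{\tilde R}_{\tilde\nu}(\phi)=\sum_{\Pi\in\mathcal A(G_E)^\theta}\tilde a(\Pi)\,\mathrm{tr}\,\Pi(\phi).\tag{2.4}$$
The sums run over representations trivial on $A_\infty$ with the given infinitesimal character. They are finite for test functions of fixed level and $K$-types. If $\pi$ is not Eisenstein, then $a(\pi)=m(\pi)$. If $\Pi$ is not Eisenstein, then $\tilde a(\Pi)=m_\theta(\Pi)$.

## 3. The two sets of endoscopic data coincide

The next lemma is where we use that $\ell$ is good.

**Lemma 3.1.** *Let $\mathcal G\subset\hat G\rtimes\Gamma_0$ be a subgroup containing a maximal torus $\hat T$ of $\hat G$. Let $C\subset\hat T$ be its centralizer in $\hat G$. Then $\pi_0(C)$ has order prime to $\ell$. In particular, $C$ is $\ell$-divisible.*

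*Proof.* The diagonalizable group $C$ is the product of $C^0$ and a finite group. So it suffices to show that every $x\in C$ of $\ell$-power order lies in $C^0$.

Let $\Sigma$ be the root system of $\hat G$, and let $\Sigma_x=\{\alpha:\alpha(x)=1\}$. As $\ell$ is good, $\mathbb Z\Sigma/\mathbb Z\Sigma_x$ has no $\ell$-torsion [SS, I.4]. Hence a root $\alpha\in\mathbb Q\Sigma_x$ satisfies $\alpha(x)^m=1$ for some $m$ prime to $\ell$, which forces $\alpha\in\Sigma_x$. The connected group $\hat L=\mathrm{Cent}(x,\hat G)$ is therefore a Levi subgroup. Its centre is a torus, because $Z$ is one.

The group $\mathcal G$ normalizes $\hat L$, and $\mathcal G\cap\hat G\subset\hat L$. So $\mathcal G$ acts on $Z(\hat L)$ through a subgroup of $\Gamma_0$, of order $n$ prime to $\ell$. The norm map for this action has connected image, which lies in $C$ and contains $x^n$. Thus $x^n\in C^0$, and so $x\in C^0$. ∎

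**Corollary 3.2.** *Let $k\supset F$ be a $p$-adic field and $T\subset G_k$ a maximal torus. Then $H^1(k,T)$ has order prime to $\ell$.*

*Proof.* This group is dual to $\pi_0(\hat T^{\Gamma_k})$. The Galois group acts on $\hat T$ through a subgroup of $(N(\hat T)/\hat T)\rtimes\Gamma_0$. Apply Lemma 3.1 to its inverse image in $N(\hat T)\rtimes\Gamma_0$. ∎

We also have $\ker^1(W_F,Z)=1$. Indeed, a locally trivial class restricts to a locally trivial homomorphism on $\ker(W_F\to\Gamma_0)$, so it comes from $H^1(\Gamma_0,Z)$. By Chebotarev's theorem it vanishes on every cyclic subgroup of $\Gamma_0$. These include the Sylow subgroups, so the class is trivial. The same argument over $E$ gives $\ker^1(W_F,Z(\hat R))=1$.

Consequently, locally or globally, the element $s$ of an endoscopic datum can be adjusted by the centre so that it commutes with the subgroup $\mathcal H$ of the $L$-group attached to the datum. For $G$, connectedness of centralizers then gives $\mathcal H=\mathrm{Cent}(s,{}^LG)$.

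Conversely, suppose the conjugacy class of a semisimple element $s$ is Galois-stable. Since $Z$ is connected, $\mathrm{Cent}(s,{}^LG)$ is the image of an $L$-embedding $\xi:{}^LH\to{}^LG$ [L2, Proposition 1]. For global elliptic data we take $\xi$ bounded on $W_F$, and make an unramified central twist so that it respects triviality on $A_\infty$.

**Construction.** Let $e=(H,\xi,s)$ be a local or global datum for $G$. By Lemma 3.1 there is a Galois-fixed $t\in Z(\hat H)$ with $t^\ell=s$. Put
$$\tilde e=(H,\ \mathrm{diag}\circ\xi,\ \tilde s),\qquad\tilde s=(t,\dots,t)\hat\theta .$$
An element of $\hat R$ that commutes with $\tilde s$ commutes with $\tilde s^\ell=(s,\dots,s)$, so it lies in $\hat H^\ell$. As $t$ is central in $\hat H$, the centralizer of $\tilde s$ in $\hat R$ is the diagonal $\hat H$. The image of $\mathrm{diag}\circ\xi$ commutes with $\tilde s$. So $\tilde e$ is an endoscopic datum for $\tilde R$. Data of this shape occur in Kottwitz's work on Shimura varieties; see [K3].

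**Proposition 3.3.** *Over $F$, the map $e\mapsto\tilde e$ is a bijection between the equivalence classes of elliptic data for $G$ and for $\tilde R$. Moreover $\iota(\tilde e)=\ell^{-r}\iota(e)$.*

*Proof.* By the discussion above, data for $G$ are classified by the $\Gamma$-stable semisimple classes in $\hat G$, modulo multiplication by $Z^\Gamma$.

Send $\tilde s\in\hat R\hat\theta$ to the first component of $\tilde s^\ell$. This gives a $\Gamma$-equivariant bijection from the semisimple $\hat R$-classes in $\hat R\hat\theta$ to the semisimple classes in $\hat G$. The first projection identifies the centralizers, which are therefore connected. So a datum for $\tilde R$ is also determined by a $\Gamma$-stable semisimple class in $\hat G$, and the construction realizes every such class.

We have $Z(\hat R)^\Gamma=\mathrm{diag}(Z^\Gamma)$. Multiplying $\tilde s$ by $\mathrm{diag}(z)$ multiplies $s$ by $z^\ell$. By Lemma 3.1, the $\ell$-th power map of $Z^\Gamma$ is surjective, with kernel of order $\ell^r$. Hence the two equivalence relations agree. On both sides, ellipticity means $Z(\hat H)^{\Gamma,0}=Z^{\Gamma,0}$. This proves the bijection.

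The same description gives
$$\mathrm{Aut}(e)/\hat H=\{z\in Z^\Gamma:zs\sim s\},\qquad\mathrm{Aut}(\tilde e)/\hat H=\{z\in Z^\Gamma:z^\ell s\sim s\},$$
where $\sim$ denotes conjugacy in $\hat G$. The order of the second group is $\ell^r$ times that of the first.

The other terms of (2.3) agree. Indeed, $\tau(R)=|\pi_0(Z^\Gamma)|=\tau(G)$. The $\pi_0$-term is $1$ on both sides, since $Z^{\Gamma,0}\subset\hat H$. Finally, $\theta$ acts trivially on $\mathfrak a_R$. ∎

Recall that $e$ is *relevant* over a field if some maximal torus of $H$ has an admissible embedding into $G$ over that field.

**Lemma 3.4.** *If a global elliptic datum $e$ is relevant at every place, then it is relevant over $F$.*

*Proof.* We first find a finite place $u$ at which $G$ is quasi-split and $e$ is elliptic. Since $\mathcal H=\mathrm{Cent}(s,{}^LG)$, the Galois action on $Z(\hat H)$ factors through $\Gamma_0$. If $\Gamma_0$ is cyclic, choose $u$ whose Frobenius element generates $\Gamma_0$.

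Suppose $\Gamma_0=S_3$. By ellipticity, we may multiply $s$ by an element of $Z^{\Gamma,0}$ to give it finite order. Let $\hat T$ be the pinned torus. Compact conjugacy classes in $\hat G$ correspond to the orbits of $\Omega=\pi_1(\hat G)=X^*(Z(G))$ on the closed fundamental alcove in $X_*(\hat T)\otimes\mathbb R$, central directions included.

Now $\Omega$ is a permutation lattice. It therefore acts freely, and $H^1(\Gamma_0,\Omega)=0$. So the $\Gamma_0$-stable orbit attached to $s$ contains a fixed point, and we may assume $s\in\hat T^{\Gamma_0}$. Then $\Gamma_0$ acts on $Z(\hat H)\subset\hat T$ by the pinned action. An element of order $3$ has the same orbits on the simple roots as $\Gamma_0$, hence the same invariants in $X_*(\hat T/Z)\otimes\mathbb Q$. So we may choose $u$ with Frobenius element of order $3$.

By weak approximation, choose a maximal $F$-torus of $H$ that is elliptic at $u$ and embeds in $G$ at the finitely many places where $G$ is not quasi-split. It embeds at all other places by [K1].

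Its admissible embeddings into $G$ form a homogeneous space under the simply connected group $G_{\rm der}$. The stabilizer is a torus whose natural $F$-form is anisotropic at $u$. Such a space satisfies the Hasse principle [Bo, §7]. ∎

## 4. The local comparison

Let $k$ be a completion of $F$ and put $k'=E\otimes_Fk$. Either $k'=k^\ell$, or $k'$ is a field and $k$ is $p$-adic. For a maximal $k$-torus $T\subset G$, let $T^R=\mathrm{Res}_{k'/k}T$ and let $N:T^R\to T$ be the norm.

A **Shintani pair** is a pair $(\gamma,\delta\theta)\in G(k)\times\tilde R(k)$ such that $\delta\in T(k')$ for some maximal $k$-torus $T$, and $\gamma=N\delta$ is regular. Then $(\delta\theta)^\ell=\gamma$. The centralizers of $\gamma$ in $G$ and of $\delta\theta$ in $R$ both equal $T$.

In general a norm map exists only on stable classes. In admissible degree it exists on rational classes.

**Lemma 4.1.**

1. *If $\delta,\delta'\in T(k')$ have the same norm, then $\delta\theta$ and $\delta'\theta$ are conjugate under $T(k')$.*
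2. *Let $(\gamma,\delta\theta)$ be a Shintani pair. There is a bijection between the rational classes in the stable class of $\gamma$ and those in the stable class of $\delta\theta$, under which corresponding classes are represented by Shintani pairs.*
3. *If $k'$ is a field and $G$ is quasi-split over $k$, then every strongly regular $x\in\tilde R(k)$ is conjugate to a member of a Shintani pair.*

*Proof.* Parts (1) and (2) are immediate if $k'=k^\ell$. Assume that $k'$ is a field.

(1) The obstruction lies in $H^1(k'/k,T(k'))$. This group is killed by $\ell$ and embeds in $H^1(k,T)$. It vanishes by Corollary 3.2.

(2) The two sets of classes are parametrized by the kernels of
$$H^1(k,T)\to H^1(k,G)\qquad\text{and}\qquad H^1(k,T)\to H^1(k',G).$$
Put $D=G/G_{\rm der}$. The group $H^1(k,D)$ is killed by $|\Gamma_0|$, so it injects into $H^1(k',D)$. By Kneser's theorem, $H^1(k,G)\to H^1(k,D)$ has trivial kernel. Hence the two kernels coincide.

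An element of this kernel is represented by a cocycle $g^{-1}\sigma(g)$ with $g\in G(\bar k)$. The corresponding classes are those of $g\gamma g^{-1}$ and $g\delta g^{-1}\theta$. These form a Shintani pair for the torus $gTg^{-1}$.

(3) The geometric conjugacy class of $x^\ell\in G(k')$ is defined over $k$. By [K1] it contains some $\gamma\in G(k)$. Let $T$ be the centralizer of $\gamma$, and put $T^1=\ker N=(1-\theta)T^R$.

Over $\bar k$, write $x=g\,\delta\theta\,g^{-1}$ with $g\in R(\bar k)$, $\delta\in T^R(\bar k)$ and $N\delta=\gamma$. Then $u_\sigma=g^{-1}\sigma(g)$ centralizes $\gamma$, so it lies in $T^R$. Rationality of $x$ gives
$$\delta\,\sigma(\delta)^{-1}=(1-\theta)(u_\sigma).$$
The class of the left side in $H^1(k,T^1)$ is the obstruction to $\gamma\in NT(k')$. It is killed by $\ell$, since $\gamma^\ell=N\gamma$. The right side comes from $H^1(k,T^R)=H^1(k',T)$, which has order prime to $\ell$. So the class vanishes, and $\gamma=N\delta'$ for some $\delta'\in T(k')$. Now $x$ is stably conjugate to $\delta'\theta$, and (2) applies. ∎

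The next lemma is related to Kottwitz's comparison of transfer factors in [K3]. We need it for inner forms as well.

**Lemma 4.2.** *Let $e$ be a local datum, and let $(\gamma_j,\delta_j\theta)$, $j=1,2$, be Shintani pairs. An element $y_j\in H(k)$ corresponds to $\gamma_j$ for $e$ if and only if it corresponds to $\delta_j\theta$ for $\tilde e$. In that case*
$$\frac{\tilde\Delta(y_1,\delta_1\theta)}{\tilde\Delta(y_2,\delta_2\theta)}=\frac{\Delta(y_1,\gamma_1)}{\Delta(y_2,\gamma_2)}.$$

*Proof.* Let $T_j$ be the centralizer of $\gamma_j$. The norm identifies $T_j^R/(1-\theta)T_j^R$ with $T_j$, and it is dual to the diagonal map. This proves the first assertion.

For the second we use the formula for the relative transfer factor in [MW, I.2.2]. The ordinary factor is its special case $\theta=1$.

The restricted roots of $T_j^R$ are the roots $\alpha$ of $T_j$, with the same Galois action. The sum of a $\theta$-orbit of roots takes the value $\alpha(\gamma_j)$ at $\delta_j$. The sum of the dual orbit takes the value $\alpha^\vee(t^\ell)=\alpha^\vee(s)$ at $(t,\dots,t)$. We may thus use the same $a$-data and $\chi$-data on both sides, and the terms $\Delta_{II}$ agree. The discriminant terms agree by our convention.

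The remaining term is the inverse of a Tate–Nakayama pairing $\langle(V,q),(\hat V,\mathbf s)\rangle$ for a complex of tori $U\xrightarrow{1-\theta}Q$. For $G$ the tori are
$$U^G=(T_{1,\rm sc}\times T_{2,\rm sc})/Z(G_{\rm sc}),\qquad Q^G=(T_1\times T_2)/Z(G),$$
with the centres embedded antidiagonally. For $R$ they are the Weil restrictions $U^R$ and $Q^R$. The four entries of the pairing are as follows.

- $V$ is a Galois cocycle in $U$. It is built from the $a$-data, from pinnings containing the $T_j$, and from cochains in the simply connected group that record how Galois moves these pinnings.
- $q\in Q$ is the image of $(\gamma_1,\gamma_2^{-1})$ for $G$. For $R$, with base point $\theta$, it is the image of $(\delta_1,\delta_2^{-1})$.
- $\hat V$ is a Weil group cocycle in $\hat Q$. It is built from the $L$-embedding, the $\chi$-data and the dual pinnings.
- $\mathbf s\in\hat U$ is the image of $(s_{\rm sc},s_{\rm sc})$. Here $s_{\rm sc}$ is a lift to the simply connected dual group of the adjoint image of $s$, or of $(t,\dots,t)$ in the case of $R$.

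Make every choice for $R$ by applying the diagonal map to the choice for $G$. Diagonal pinnings are preserved by $\theta$, so $\theta$ is a legitimate base point. Choose a lift $t_{\rm sc}$ for $t$. Use $(t_{\rm sc},\dots,t_{\rm sc})$ for $R$ and $t_{\rm sc}^\ell$ for $G$.

Let $i:U^G\to U^R$ be the diagonal map, whose dual $\hat i$ is the product map. With these choices,
$$V^R=i(V^G),\qquad Nq^R=q^G,\qquad\hat V^R=\hat N(\hat V^G),\qquad\hat i(\mathbf s^R)=\mathbf s^G.$$
Consider the morphisms of complexes
$$[U^R\xrightarrow{1-\theta}Q^R]\ \xleftarrow{(i,\,\mathrm{id})}\ [U^G\xrightarrow{0}Q^R]\ \xrightarrow{(\mathrm{id},\,N)}\ [U^G\xrightarrow{0}Q^G].$$
Since $q^R$ is $k$-rational, $(V^G,q^R)$ is a hypercocycle of the middle complex. It maps to $(V^R,q^R)$ and to $(V^G,q^G)$. The two dual hypercocycles both pull back to $(\hat V^R,\mathbf s^G)$. By functoriality, the two pairings are equal. ∎

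Call $\Delta$ and $\tilde\Delta$ **compatible** if $\tilde\Delta(y,\delta\theta)=\Delta(y,\gamma)$ for all Shintani pairs and all corresponding $y$. By Lemma 4.2, it suffices to check this on one such triple.

**Definition.** Test functions $\phi$ on $\tilde R(k)$ and $f$ on $G(k)$ **match** if:

- $O_{\delta\theta}(\phi)=O_\gamma(f)$ for every Shintani pair;
- their orbital integrals vanish on the strongly regular classes that contain no member of a Shintani pair.

**Lemma 4.3.** *If $\phi$ and $f$ match and the transfer factors are compatible, then $\phi^{\tilde e}$ and $f^e$ have the same stable orbital integrals. If $e$ is not relevant over $k$, these are zero.*

*Proof.* Fix $y$. On each side, the elements corresponding to $y$ form at most one stable class. If either class contains a member of a Shintani pair, then the two sums (2.1) agree term by term, by Lemmas 4.1(2) and 4.2. Otherwise both sums vanish. ∎

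**Proposition 4.4.**

1. *If $k'=k^\ell$, then $(\phi_1\otimes\dots\otimes\phi_\ell)\theta$ matches $\phi_1*\dots*\phi_\ell$.*
2. *If $k'$ is a field, every $f$ supported close enough to $1$ matches some $\phi$.*
3. *If $k'$ is a field and $G$ is quasi-split over $k$, every $\phi$ matches some $f$.*
4. *Let $k=F_v$ with $v\notin S$, and let $b$ be the base change homomorphism of spherical Hecke algebras. For spherical $h$, the function $g\theta\mapsto h(g)$ matches $b(h)$.*

*Proof.* (1) Number the factors so that $\theta(g_1,\dots,g_\ell)=(g_2,\dots,g_\ell,g_1)$. The assertion is then the usual change of variables [AC, Chapter 1, §5].

(2) Fix a faithful representation of $G$. Let $\mathcal N_\epsilon\subset G(k)$ be the open set of elements whose eigenvalues $\lambda$ all satisfy $|\lambda-1|<\epsilon$. For small $\epsilon$, the logarithm shows that $x\mapsto x^\ell$ is a homeomorphism $\mathcal N_\epsilon\to\mathcal N_{\epsilon|\ell|}$. The same holds over $k'$.

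We claim that, for small $\epsilon$, the map
$$R(k)\times^{G(k)}\mathcal N_\epsilon\to\tilde R(k),\qquad(g,x)\mapsto g\,x\theta\,g^{-1},$$
is an open embedding. Its differential is bijective, because the eigenvalues of $\mathrm{Ad}(x\theta)$ on $\mathrm{Lie}\,R/\mathrm{Lie}\,G$ are close to nontrivial $\ell$-th roots of unity. For injectivity, suppose $gx\theta g^{-1}=x'\theta$. Taking $\ell$-th powers and then $\ell$-th roots gives $gxg^{-1}=x'$. So $g$ commutes with $\theta$, that is, $g\in G(k)$.

Let $f$ be supported in $\mathcal N_{\epsilon|\ell|}$, and choose $\beta\in C_c^\infty(R(k))$ with integral $1$. Put
$$\phi(g\,x\theta\,g^{-1})=\int_{G(k)}\beta(gh)\,f(h^{-1}x^\ell h)\,dh\qquad(x\in\mathcal N_\epsilon),$$
and extend $\phi$ by zero. Fubini's theorem gives $O_{x\theta}(\phi)=O_{x^\ell}(f)$ for regular semisimple $x\in\mathcal N_\epsilon$. Every strongly regular class meeting either support contains a member of a Shintani pair $(x^\ell,x\theta)$.

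Now let $(\gamma,\delta\theta)$ be any Shintani pair, with torus $T$. If $\gamma\notin\mathcal N_{\epsilon|\ell|}$, both orbital integrals vanish. Otherwise $\gamma=x^\ell=Nx$ with $x\in T(k)\cap\mathcal N_\epsilon$. Then $\delta\theta$ is conjugate to $x\theta$ by Lemma 4.1(1), and the orbital integrals agree.

(3) Put $\Phi(\gamma)=O_{\delta\theta}(\phi)$ if $(\gamma,\delta\theta)$ is a Shintani pair, and $\Phi(\gamma)=0$ if $\gamma$ belongs to no such pair. This is a well-defined invariant function, by Lemma 4.1(1).

Let $e$ be elliptic over $k$, and use compatible factors. By Lemma 4.1(3) and the proof of Lemma 4.3,
$$\Phi^e(y)=\sum_x\tilde\Delta(y,x)\,O_x(\phi).\tag{4.1}$$
The right side is a stable orbital integral, by (Q1). By (Q2), $\Phi$ is the orbital integral of some $f$, and this $f$ matches $\phi$.

(4) By (1), we may assume that $k'$ is a field. Let $\Phi_h$ be the function attached in (3) to $g\theta\mapsto h(g)$.

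Every elliptic datum $e$ over $k$ is unramified, since $\mathrm{Cent}(s,{}^LG)$ contains inertia. Take $\xi$ unramified and $\Delta$ normalized. The compatible factor $\tilde\Delta$ is a constant $c_e$ times the normalized twisted factor. By (4.1) and the two fundamental lemmas,
$$\Phi_h^e(y)=c_e\,SO_y\big(b(h)^e\big)\quad\text{for all }h.$$
By the uniqueness in (Q2), it remains to show that $c_e=1$. The unit of the Hecke algebra of $H$ has positive stable orbital integrals near $1$. So it suffices to prove that
$$O_{\delta\theta}(1_{G(\mathcal O_{k'})\theta})=O_\gamma(1_{G(\mathcal O_k)})$$
for Shintani pairs with $\delta$ close to $1$ in $T(k')$. We use Kottwitz's argument [K2].

Let $\breve k$ be the completed maximal unramified extension of $k$, with Frobenius $\sigma$. Write $\theta=\sigma^j$ on $k'$. Each of the two integrals counts the $T(k)$-orbits on a set of fixed points in $G(\breve k)/G(\mathcal O_{\breve k})$, weighted by the inverse volumes of their stabilizers. The two sets are the fixed points of $\langle\delta\sigma^j,\sigma^\ell\rangle$ and of $\langle\gamma,\sigma\rangle$.

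Choose integers $m,n$ with $mj+n\ell=1$. The first group is generated by
$$\gamma=(\delta\sigma^j)^\ell\sigma^{-j\ell}\qquad\text{and}\qquad\delta'\sigma=(\delta\sigma^j)^m\sigma^{n\ell}.$$
Here $\delta'\in T(k')$ is close to $1$, so Lang's theorem gives $\delta'=c\,\sigma(c)^{-1}$ with $c\in T(\breve k)$. The first group is then $c\langle\gamma,\sigma\rangle c^{-1}$. Translation by $c$ is a $T(k)$-equivariant bijection between the two fixed sets. ∎

## 5. The trace identity

Since the archimedean places split, an infinitesimal character $\nu$ of $G$ gives an infinitesimal character $\tilde\nu=(\nu,\dots,\nu)$ of $R$.

**Theorem 5.1.** *If $\phi=\otimes_v\phi_v$ and $f=\otimes_vf_v$ match at every place, then*
$$I^{\tilde R}_{\tilde\nu}(\phi)=\ell^{-r}\,I^G_\nu(f).$$

*Proof.* We compare the two expansions (2.2) using Proposition 3.3. An infinitesimal character $\nu'$ of $H$ maps to $\tilde\nu$ if and only if it maps to $\nu$. So it suffices to show that $\phi^{\tilde e}$ and $f^e$ have the same stable orbital integrals for each elliptic $e$.

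If $e$ is not relevant at some place, both are zero by Lemma 4.3.

Otherwise, Lemma 3.4 gives a maximal $F$-torus $T\subset G$ coming from $H$. Choose $\delta\in T(F)$ such that $\gamma=\delta^\ell=N\delta$ is regular, and let $y\in H(F)$ correspond to $\gamma$. Normalize the local factors by
$$\Delta_v(y,\gamma)=\tilde\Delta_v(y,\delta\theta)=1\quad\text{for all }v.$$
By (Q3), their products are the canonical adelic factors. By Lemma 4.2, they are compatible at every place. Lemma 4.3 finishes the proof. ∎

Let $\Lambda$ be an irreducible admissible $\theta$-invariant representation of $R(\mathbb A_F^{S_0})$, spherical outside $S$. Let $\mathcal X(\Lambda)$ be the set of $\Pi\in\mathcal A(G_E)$ with $\Pi^{S_0}\cong\Lambda$. The definition of lifting involves only places outside $S_0$, so we may let $\mathcal Y(\Lambda)$ be the set of $\pi\in\mathcal A(G)$ that $\Lambda$ lifts. Put $\tilde a(\Pi)=0$ if $\Pi$ is not $\theta$-invariant.

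**Corollary 5.2.** *Suppose that $\Lambda$ is trivial on $A_\infty$. For matching $\phi,f$ at $S_0$, we have an equality of finite sums*
$$\sum_{\Pi\in\mathcal X(\Lambda)}\tilde a(\Pi)\,\mathrm{tr}\,\Pi_{S_0}(\phi)=\ell^{-r}\sum_{\pi\in\mathcal Y(\Lambda)}a(\pi)\,\mathrm{tr}\,\pi_{S_0}(f).\tag{5.1}$$

*Proof.* Take $\tilde\nu$ to be the infinitesimal character of $\Lambda$. At each split place of $S$, fix a level, or a finite set of $K$-types, at which $\Lambda$ has nonzero vectors. Apply Theorem 5.1, using Proposition 4.4(1) at these places and Proposition 4.4(4) outside $S$. Only a fixed finite set of representations then contributes to (2.4).

At a split place, a $\theta$-invariant representation has the form $\rho^{\otimes\ell}$, and its twisted trace is $\mathrm{tr}\,\rho(\phi_1*\dots*\phi_\ell)$. By the density theorem, these convolution products act by arbitrary independent endomorphisms on finitely many inequivalent simple Hecke modules.

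Outside $S$, the trace of $b(h)$ on $\pi_v$ is the value at $h$ of the base-changed Hecke character. Linear independence of characters therefore isolates the terms belonging to $\Lambda$. ∎

## 6. Proofs of Theorems B and C

A Levi $F$-subgroup $M$ of $G$ is again standard, and $\ell$ is admissible for it. Only the condition on the centre needs comment. The lattice $X^*(Z(M))$ is an extension of $X^*(Z(G))$ by the permutation lattice on the simple roots outside $M$, and extensions of permutation lattices split. The model of $G$ outside $S$ induces one of $M$.

Characters of the form $\prod|\chi_j|^{\lambda_j}$, with $\chi_j$ rational, have evident lifts. Twisting by them, we may always arrange triviality on $A_\infty$.

**Proof of Theorem B.** We first treat $\pi\in\mathcal A(G)$, by induction on the semisimple rank. The local components of $\pi$ outside $S_0$ determine a unique $\Lambda$ with $\pi\in\mathcal Y(\Lambda)$. We must show that $\mathcal X(\Lambda)\ne\emptyset$. We start with the following claim.

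$(*)$ *If some $\pi'\in\mathcal Y(\Lambda)$ is Eisenstein, then $\mathcal X(\Lambda)$ has an Eisenstein member.*

Indeed, let $\pi'$ be a constituent of $\mathrm{Ind}_P^G\tau$, where $P\neq G$ has Levi quotient $M$. By the Iwasawa decomposition, $\tau$ is spherical outside $S$. By induction it has a lift $\tau_E\in\mathcal A(M_E)$.

Consider the representation induced from $\tau_E$. At a place above a split $v$, its local component is $\mathrm{Ind}\,\tau_v$, which contains $\pi'_v$. Outside $S$, its spherical constituent has the restricted parameter of $\pi'_v$. So it has a constituent $\Pi$ with $\Pi^{S_0}\cong\Lambda$. Induction in stages shows that $\Pi$ is an Eisenstein member of $\mathcal A(G_E)$. This proves $(*)$.

By $(*)$, we may assume that no member of $\mathcal Y(\Lambda)$ is Eisenstein. Then $a(\pi')=m(\pi')>0$ for every $\pi'\in\mathcal Y(\Lambda)$.

Choose a compact open subgroup $J=\prod_{v\in S_0}J_v$ so small that $\pi_{S_0}^J\ne0$ and Proposition 4.4(2) applies to $f=1_J/\mathrm{vol}(J)$. For a matching $\phi$, the right side of (5.1) is
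$$\ell^{-r}\sum_{\pi'\in\mathcal Y(\Lambda)}m(\pi')\dim(\pi'_{S_0})^J>0.\tag{6.1}$$
So the left side is nonzero, and $\mathcal X(\Lambda)\neq\emptyset$.

Now let $\pi$ be any automorphic representation spherical outside $S$. By [L3], it is a subquotient of $\mathrm{Ind}_P^G(\tau\otimes\chi)$, with $\tau$ unitary cuspidal and $\chi$ of the form $\prod|\chi_j|^{\lambda_j}$. Lift $\tau$ and $\chi$, induce, and choose local subquotients as in $(*)$. The result lifts $\pi$, and it is automorphic by [L3]. ∎

**Proof of Theorem C.** Take $\Lambda=\Pi_0^{S_0}$, so that $\mathcal X=\mathcal X(\Lambda)$ and $\mathcal Y=\mathcal Y(\Lambda)$.

(1) By $(*)$, no member of $\mathcal Y$ is Eisenstein. Hence $\tilde a=m_\theta$ and $a=m$ in (5.1), which gives the identity. If $\mathcal Y\ne\emptyset$, then (6.1) shows that some $m_\theta(\Pi)$ is nonzero.

(2) We have $\tilde a(\Pi_0)=m_\theta(\Pi_0)\ne0$. Twisted characters of inequivalent invariant irreducible representations are linearly independent, and the sum is finite at each level. So the left side of (5.1) is nonzero for some factorizable $\phi$. By Proposition 4.4(3), $\phi$ matches some $f$. The right side is then nonzero, so $\mathcal Y\neq\emptyset$. ∎

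**Remark.** Descent fails for $\mathrm{GSp}_4$ when $\ell=2$. Let $\varepsilon$ be the quadratic character of $E/F$. Take non-dihedral unitary cuspidal representations $\tau_1,\tau_2$ of $\mathrm{GL}_2(\mathbb A_F)$ that are not twists of each other, with central characters satisfying $\omega_2=\varepsilon\omega_1$.

Their base changes are distinct and have the same central character. So they define a generic Yoshida lift on $\mathrm{GSp}_4(\mathbb A_E)$. By [GT], it is $\theta$-invariant, not Eisenstein, and of multiplicity one. If it were the base change of some $\pi$, then $\pi$ would transfer to $\tau_1\varepsilon^i\boxplus\tau_2\varepsilon^j$ on $\mathrm{GL}_4$. This transfer is self-dual up to the twist $\omega_\pi$, which forces $\omega_1=\omega_\pi=\omega_2$, a contradiction.

## 7. Proof of Theorem A

Now let $G$ be arbitrary. The degree of $E/F$ is odd, so its Galois group is solvable by the Feit–Thompson theorem. Also, $n(G_{F'})$ divides $n(G)$ for every finite extension $F'/F$. We may therefore assume that $E/F$ is cyclic of prime degree $\ell\nmid n(G)$.

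Say that a group *has base change* if all its automorphic representations have a weak base change to $E$. Tori have base change, by composition with the norm. The property passes to products.

**Step 1.** For each $i$, embed $Z(G_{i,\rm sc})$ in an induced $F_i$-torus $C_i$ that is split by the splitting field of the Dynkin diagram of $G_i$. Put
$$G_i^\sharp=(G_{i,\rm sc}\times C_i)/Z(G_{i,\rm sc}).$$
This is a standard group with centre $C_i$, and $\ell$ is admissible for it.

The algebra $E\otimes_FF_i$ is either a cyclic extension of $F_i$ of degree $\ell$, or $F_i^\ell$. In the first case Theorem B applies. In the second, base change is $\pi\mapsto\pi^{\otimes\ell}$. So $G^\sharp=\prod_i\mathrm{Res}_{F_i/F}G_i^\sharp$ has base change. Its centre $C$ is an induced torus, and $G^\sharp/C=G_{\rm ad}$.

**Step 2.** Put $G'=G\times_{G_{\rm ad}}G^\sharp$. This is a connected central extension of $G$ by $C$. The map $G'_{\rm der}\to G^\sharp_{\rm der}$ is a central isogeny onto a simply connected group, hence an isomorphism. So $G'$ embeds in
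$$G''=G^\sharp\times(G'/G'_{\rm der}),$$
and the two groups have the same derived group. By Step 1, $G''$ has base change.

For such an inclusion, Labesse and Schwermer [LS, Theorem 1.1.1] prove two statements:

- the restriction of every cuspidal representation of $G''$ contains a cuspidal representation of $G'$;
- every cuspidal representation of $G'$ occurs in such a restriction.

Apply these to corresponding Levi subgroups, and use [L3] as in §6. It follows that, outside finite sets of places, the automorphic families of Satake parameters for $G'$ are exactly the images of those for $G''$. This holds over $F$ and over $E$. Taking images under ${}^LG''\to{}^LG'$ commutes with restriction of parameters. Hence $G'$ has base change.

**Step 3.** Since $C$ is induced, $G'\to G$ is surjective on rational and on adelic points, over $F$ and over $E$. So the automorphic representations of $G$ are those of $G'$ on which $C$ acts trivially.

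Pull back an automorphic representation $\pi$ of $G(\mathbb A_F)$ to $G'$, and let $\Pi'$ be a weak base change of the pullback. The central character of $\Pi'$ on $C(\mathbb A_E)$ is automorphic and is trivial at almost every place. By weak approximation for the induced torus $C$, it is trivial. Thus $\Pi'$ descends to an automorphic representation of $G(\mathbb A_E)$, which is a weak base change of $\pi$. ∎
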